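\documentclass[11pt]{amsart}

\title[Heegaard genus exceeding twice the rank]
{Hyperbolic $3$-manifolds whose Heegaard genus exceeds twice the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\theoremstyle{remark}
\newtheorem*{definition}{Definition}

\newcommand{\Sig}{\Sigma}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\ol}{\overline}

\begin{document}

\begin{abstract}
Let $c<67/33$. We construct a closed orientable hyperbolic $3$-manifold whose
Heegaard genus is greater than $c$ times the rank of its fundamental group.
In particular, the Heegaard genus is not bounded by twice the rank.
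\end{abstract}

\maketitle

\renewcommand{\thefootnote}{}
\footnote{\textbf{2020 Mathematics Subject Classification}: 57K30, 57K32, 57M05}
\footnote{\textbf{Keywords}: Heegaard genus, rank, hyperbolic $3$-manifold, sweep-out.}

\section{Introduction}\label{sec:introduction}

The \emph{Heegaard genus} $g(M)$ of a compact orientable $3$-manifold $M$ is the
least genus of a surface dividing $M$ into two compression bodies.
The \emph{rank} $r(M)$ is the least number of generators of $\pi_1(M)$.
If $M$ is closed, then either handlebody of a Heegaard splitting carries
$\pi_1(M)$, so that $r(M)\le g(M)$.
Waldhausen \cite{Wa78} asked whether equality always holds.

Our subject is the size of the ratio $g(M)/r(M)$.
Boileau and Zieschang \cite{BZ84} answered Waldhausen's question with Seifert
manifolds of rank $2$ and genus $3$, and Schultens and Weidmann \cite{SW07} found
graph manifolds of genus $4n$ and rank at most $3n$.
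The first hyperbolic counterexamples are due to Li \cite{Li13}, who showed that
$g(M)-r(M)$ is unbounded among closed hyperbolic $3$-manifolds and raised the
corresponding question for the ratio.
In the other direction, Biringer and Souto \cite{BS17} bounded the genus of a
hyperbolic $3$-manifold in terms of its rank and injectivity radius.
We know of no published example with $g(M)/r(M)>3/2$, and a natural substitute for
Waldhausen's equality is the inequality
\[g(M)\le 2r(M)\]
(cf.\ the discussion in \cite{BS17}).
We show that this inequality is false, even for hyperbolic manifolds.

\begin{theorem}\label{thm:main}
For every $c<67/33$, there exists a closed orientable hyperbolic $3$-manifold $M$
with $g(M)>c\cdot r(M)$.
\end{theorem}

The closed examples are obtained by Dehn filling from the following ones.

\begin{theorem}\label{thm:cusped}
For any integers $j\ge7$ and $k\ge1$, there is an integer $\gamma$ with the
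following property. For every $L\ge2$, there exists a compact orientable
$3$-manifold $M$, whose boundary consists of tori and whose interior is hyperbolic,
such that
\[r(M)\le\gamma+Lj(11k+50),\qquad
g(M)\ge L\Bigl(\frac{67}{3}jk-58k-2j^2\Bigr).\]
\end{theorem}

Let us explain where the difference between the two invariants comes from.
The manifold $M$ is a tall stack of compression bodies, and the height function
oscillates many times along $\partial M$.
Some of the oscillations force extra handles in a Heegaard splitting.
Others look like the bridges of a knot.
If a stretch of the first kind is glued to a stretch of the second kind at a
suitable height, then the extra handles disappear.
This is the sort of degeneration of genus under gluing along annuli that was used by
Kobayashi \cite{Ko94} and by Li \cite{Li13}.
When the two stretches lie on the same torus, the glued space has a fundamental group
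that retracts onto $\pi_1(M)$, so the rank benefits from all such gluings at once.
A Heegaard splitting of $M$ can imitate the gluings only by disjoint annuli in a
collar of $\partial M$, and we arrange the stretches so that these annuli would have
to cross.

As long as each generator accounts for one oscillation, this mechanism gives a ratio
of at most $2$.
To go further, we insert small handlebodies, called blocks, in which three generators
account for four oscillations.
Each block creates a new oscillation that is much easier to cancel, and the main point
of the proof is that at most about one third of these can be cancelled
simultaneously.

The lower bound for the genus starts from the comparison of sweep-outs introduced by
Rubinstein and Scharlemann \cite{RS96}.
We adapt Johnson's notion of spanning \cite{Jo10} to surfaces with boundary, using a
distance estimate in the spirit of Hartshorn \cite{Ha02} and Scharlemann--Tomova
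\cite{ST06}.
The rest is a homological count and an argument in a disk.

We have no reason to believe that $67/33$ is the best constant, and we do not decide
whether $g(M)/r(M)$ is bounded.
For the relation between the latter question and the fixed price problem, see
Ab\'ert--Nikolov \cite{AN12}.

Section~\ref{sec:preliminaries} collects the known results that we use and introduces
the complexity of a filtration.
In Section~\ref{sec:construction}, we construct the manifolds and bound their rank.
In Section~\ref{sec:sweep-out}, we turn a Heegaard splitting into a filtration in
standard position, and we check hyperbolicity.
Theorem~\ref{thm:cusped} is proved in Section~\ref{sec:proof}, and
Theorem~\ref{thm:main} is deduced from it in Section~\ref{sec:closed}.

\section{Preliminaries}\label{sec:preliminaries}

All homology groups have coefficients in $\mathbb{Z}/2$.
For a pair of spaces $(X,A)$, we put
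\[\delta(X,A):=b_1(X,A)-b_0(X,A).\]
If a pair is the union of two subpairs $\mathbf{X}_1$ and $\mathbf{X}_2$, then the
last six terms of the Mayer--Vietoris sequence give
\begin{equation}\label{eq:MV}
\delta(\mathbf{X}_1\cup\mathbf{X}_2)\ge
\delta(\mathbf{X}_1)+\delta(\mathbf{X}_2)-\delta(\mathbf{X}_1\cap\mathbf{X}_2).
\end{equation}
A simple closed curve in a surface is \emph{essential} if it is neither trivial nor
parallel to the boundary.

\subsection{Curves and surfaces}\label{sub:curves}

Let $\Sig$ be a compact connected orientable surface with $\chi(\Sig)\le-3$.
We write $d$ for the metric on its curve graph $\Cc(\Sig)$.
This graph has infinite diameter, and two essential curves meeting in $n$ points are
at distance at most $2n+1$ (Masur--Minsky \cite{MM99}).

Suppose that $\Sig$ is the boundary of a handlebody of genus at least two, punctured
by the endpoints of a possibly empty trivial tangle, or the boundary of a ball
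punctured by a trivial tangle with four strings.
Then there are curves arbitrarily far from the set of curves that bound disks in the
exterior of the tangle, because there are Heegaard splittings and bridge splittings of
arbitrarily large distance (Hempel \cite{He01}, Blair--Tomova--Yoshizawa \cite{BTY13},
Ichihara--Saito \cite{IS13}).
The homeomorphisms of $\Sig$ fixing $\partial\Sig$ have finitely many orbits on the
vertices of $\Cc(\Sig)$.
Hence any given essential curve can be moved arbitrarily far from this set by such a
homeomorphism.

\begin{theorem}[Waldhausen {\cite[\S3]{Wa68}}]\label{thm:product}
Let $F$ be a compact connected orientable surface with $\chi(F)<0$.
Let $S\subset F\times(0,1)$ be a properly embedded, compact, connected, two-sided
incompressible surface, other than a sphere, whose boundary curves are nontrivial in
$\partial F\times(0,1)$.
Then $S$ is isotopic to $F\times\{1/2\}$, or it is an annulus parallel into
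$\partial F\times(0,1)$.
\end{theorem}

\subsection{Filtrations}\label{sub:filtrations}

Let $N$ be a closed connected orientable $3$-manifold.
A \emph{filtration} of $N$ is a sequence
$\emptyset=N_0\subset N_1\subset\dots\subset N_n=N$ of compact $3$-dimensional
submanifolds with disjoint boundaries.
We call the surfaces $\partial N_i$ the \emph{levels}, and the closures of the sets
$N_i\setminus N_{i-1}$ the \emph{slabs}.
Neither need be connected.
We use the words \emph{earlier} and \emph{later} for their order.
For the $i$-th slab $R$, set $\partial_-R:=\partial N_{i-1}$,
$\partial_+R:=\partial N_i$ and
\[\delta^\pm(R):=\delta(R,\partial_\pm R).\]
The same notation applies to a union of components of a slab.
By Lefschetz duality, we have
\begin{equation}\label{eq:duality}
\delta^+(R)-\delta^-(R)=\chi(R,\partial_-R)
=\tfrac12\bigl(\chi(\partial_+R)-\chi(\partial_-R)\bigr).
\end{equation}
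Thus $\sum_R\delta^-(R)=\sum_R\delta^+(R)$, where $R$ runs over all slabs.
We call this number the \emph{complexity} of the filtration.
It is unchanged if the order of the slabs is reversed.
If the levels are parallel copies of a Heegaard surface of genus $g$, then the
complexity is $g-1$.

\begin{lemma}\label{lem:surgery}
Neither of the following operations increases the complexity.
\begin{enumerate}
\item Surgery of a level along a disk whose interior misses all levels.
\item Deletion of a sphere component of a level that bounds a ball whose interior
misses all levels.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\partial N_i$ be the level in question.
Reversing the order if necessary, we may assume that the disk or the ball lies in the
$(i+1)$-st slab.
The operation then attaches a $2$-handle or a $3$-handle to $N_i$.
This changes neither $H_0$ nor $H_1$ of $(N_{i+1},N_i)$.
For $(N_i,N_{i-1})$, it preserves $H_0$ and replaces $H_1$ by a quotient.
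\end{proof}

Suppose that a disk meets one level only in its boundary, but crosses other levels.
We can first surger the other levels along innermost subdisks, and then surger the
given level along the disk.
So this operation does not increase the complexity either.

\section{The manifolds and their rank}\label{sec:construction}

Fix $j\ge7$, $k\ge1$ and $L\ge2$, and put $G:=23jkL$.

\subsection{Pieces}\label{sub:pieces}

A \emph{piece} $H$ is a product $\Sig\times[0,1]$, where $\Sig$ is a compact connected
oriented surface, possibly with handles attached to one of its two sides.
We call $\Sig\times\{1/2\}$ the \emph{gate} of $H$.
The boundary of $H$ consists of $\partial\Sig\times[0,1]$ and two \emph{ends}, the
\emph{top} and the \emph{bottom}.
Each end is divided into annuli and \emph{faces}, in one of the following ways.
\begin{itemize}
\item An end without handles is called \emph{flat}.
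It is a copy of $\Sig$, and it comes with a nonempty family of disjoint annuli with
essential cores.
The faces are the complementary components.
\item An end with handles is called \emph{primitive}.
Here $2$-handles are attached along curves that cut off disjoint pairs of pants, each
containing two components of $\partial\Sig$.
The end is then the disjoint union of one face and of one annulus for each $2$-handle.
\end{itemize}
We also allow two special kinds of pieces.
A \emph{terminal piece} is a handlebody, with one closed flat end and one empty end.
A \emph{block} is the exterior of a trivial tangle with four strings in a ball.
Its gate is a sphere with eight holes.
Its primitive end is produced by three $2$-handles, and consists of four annuli and no
face.
Its flat end has a single annulus, which separates the two endpoints of each string.
So a block has two faces, each a sphere with five holes.

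An annulus in an end is a \emph{minimum} if the end is a flat top or a primitive
bottom.
Otherwise it is a \emph{maximum}.

Every piece $H$ has a flat end.
Let $\Ac(H)\subset\Cc(\Sig)$ be the set of cores of its annuli.
If the other end is flat, let $\Bc(H)$ be the set of cores of the annuli in that end.
Otherwise, let $\Bc(H)$ be the set of essential curves in the gate that bound disks in
$H$.
We put $d(H):=d(\Ac(H),\Bc(H))$.

\subsection{The construction}\label{sub:construction}

The manifold $M$ will be obtained by gluing pieces along faces.
We first describe one period of the construction.
It uses \emph{main pieces} $H_0,\dots,H_{8j}$ with gates $\Sig_0,\dots,\Sig_{8j}$.
The top of $H_{m-1}$ and the bottom of $H_m$ share a \emph{main face} $F_m$.
For each $1\le n\le j$, there are also $k$ \emph{lower blocks}, whose tops are flat and
whose faces are faces of the bottom of $H_{4n-1}$.
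The \emph{mirror image} of any part of this description is obtained by exchanging
$H_m$ with $H_{8j-m}$ and tops with bottoms.
The mirror images of the lower blocks are $jk$ further blocks, the \emph{upper blocks}.
There are no other faces.

We prescribe the annuli by writing each boundary torus as a cyclic word, in which
minima and maxima alternate.
For $1\le n\le j$, we use the following letters, and each occurrence of a letter stands
for a different annulus.
\begin{center}
\begin{tabular}{l|l|l}
letter & kind & position\\ \hline
$u$ & flat minimum & top of $H_{4n-4}$\\
$x$ & primitive minimum & bottom of $H_{4n-3}$\\
$y$ & primitive maximum & top of $H_{4n-2}$\\
$w$ & flat maximum & bottom of $H_{4n-1}$\\
$y'$ & primitive maximum & top of $H_{4n-1}$\\
$w'$ & flat maximum & bottom of $H_{4n}$\\
$c_i$ & flat minimum & top of the $i$-th block below $H_{4n-1}$\\
$a_i^1,\dots,a_i^4$ & primitive minima & bottom of that block
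\end{tabular}
\end{center}
With these letters, we form the words
\begin{align*}
P_n&:=y(xy)^{2k+1}, &
Q_n&:=(wuw)\,c_1\,(wuw)\,c_2\cdots c_k\,(wuw),\\
P_n^e&:=y'a_1^e\,y'a_2^e\cdots y'a_k^e\,y'\quad(1\le e\le4), &
Q'_n&:=w'(uw')^{4k+3}.
\end{align*}
We denote mirror images by a bar.
The period has the boundary tori
\begin{align*}
T&:\quad P_1,\dots,P_j,\ \ \ol P_1,\dots,\ol P_j,\ \
Q_1,\dots,Q_j,\ \ \ol Q_1,\dots,\ol Q_j,\\
T'&:\quad Q'_1,\dots,Q'_j,\ \ P^1_1,\dots,P^1_j,\ \ \dots,\ \ P^4_1,\dots,P^4_j,
\end{align*}
and $\ol T{}'$.
Here, to make minima and maxima alternate, we insert between cyclically consecutive
words a flat minimum in the top of $H_0$, a flat maximum in the bottom of $H_{8j}$, or
one of each.
We call $P^e_1,\dots,P^e_j$ the $e$-th \emph{row} of $T'$.
Finally, for each $n$ we add a torus with just two letters, a flat minimum in the top
of $H_{4n-3}$ and a flat maximum in the bottom of $H_{4n-2}$, together with its mirror
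image.
These $2j$ tori ensure that every piece has a flat end.

The words determine the surfaces as follows.
Two consecutive letters give a \emph{strand}, which runs upward from the minimum to
the maximum.
It contributes one boundary circle to each face and each gate on its way.
This includes the gate of the piece containing either letter exactly when that letter
is primitive.
The two strands at a letter of a block pass through different faces of the block.
Start with a closed surface $\Sig_0$ of genus $\gamma$.
Given $\Sig_{m-1}$, we obtain a connected surface $F_m$ by cutting out the prescribed
annuli and faces of upper blocks, or by attaching the prescribed $2$-handles.
Given $F_m$, we obtain $\Sig_m$ by gluing on the prescribed annuli and faces of lower
blocks, or by taking connected sums with annuli.
We fix $\gamma$, depending only on $j$ and $k$, so large that all this is possible and
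every $F_m$ has genus at least $23jk$.
Counting the letters $x$, $y$, $y'$ and the lower blocks, we find
\begin{equation}\label{eq:euler}
\tfrac12\bigl(\chi(\Sig_{4j})-\chi(\Sig_0)\bigr)
=j\bigl(-(2k+1)+(2k+2)+(4k+4)-3k\bigr)=j(k+5).
\end{equation}
By symmetry, $\Sig_{8j}$ is again a closed surface of genus $\gamma$.

Now stack $L$ periods, letting the piece $H_{8j}$ of each period be the piece $H_0$ of
the next.
Take the first and the last piece of the whole stack to be terminal pieces.
By Section~\ref{sub:curves}, we can reglue each piece along its gate, by a
homeomorphism fixing the boundary, so that
\begin{equation}\label{eq:distance}
d(H)\ge50G\quad\text{for every piece $H$.}
\end{equation}
This defines $M$.

The face of a primitive end is incompressible in its piece.
The same holds for a face of a flat end, by \eqref{eq:distance}.
Consequently, $M$ is irreducible and every piece is $\pi_1$-injective in $M$.

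\subsection{The rank}\label{sub:rank}

\begin{proposition}\label{prop:rank}
We have $r(M)\le\gamma+Lj(11k+50)$.
\end{proposition}

\begin{proof}
In each piece, collapse $\partial\Sig\times[0,1]$ to $\partial\Sig$.
This does not change the homotopy type of $M$.
Each strand becomes a circle, and each word becomes an annulus in $\partial M$ that is
the union of its letters.

The words $P_n$ and $Q_n$ have the same length.
The word $Q'_n$ consists of four subwords $w'(uw')^k$ separated by three letters $u$,
and the $e$-th of these subwords has the same length as $P_n^e$.
Let $M'$ be the space obtained from $M$ by identifying these five pairs of annuli
letter by letter, for every $n$ and every period, and by doing the same for their
mirror images.
The two annuli of a pair lie in the same torus, and we identify their cores as
parallel oriented curves.
Thus $\pi_1(M')$ is an iterated HNN extension of $\pi_1(M)$, in which each stable letter
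conjugates two elements that are already conjugate in $\pi_1(M)$.
It follows that $\pi_1(M')$ retracts onto $\pi_1(M)$.
So it is enough to bound the rank of $\pi_1(M')$.

Each identification matches an annulus in a bottom with an annulus in a top:
$x$ with $u$ or $c_i$, $w$ with $y$, $a_i^e$ with $u$, and $w'$ with $y'$.
In every case, the top comes before the bottom in the order
\[H_{4n-4},\quad\text{the blocks below $H_{4n-1}$},\quad
H_{4n-3},\quad H_{4n-2},\quad H_{4n-1},\quad H_{4n}.\]
We build $M'$ by adding the pieces in this order, and in the reverse of its mirror
image in the upper half of each period.
Then each piece is attached to the union of its predecessors along exactly its bottom,
with the following exceptions in each period.
\begin{itemize}
\item Some flat maxima are not matched with anything.
There are at most $9j$ of them between words, $2j$ in the two-letter tori, and $3j$ in
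the words $\ol Q{}'_n$.
\item The boundary circles of the $10j$ pairs of annuli give at most $20j$ further
identifications of circles.
\end{itemize}
Each exception costs at most one generator.

A piece whose bottom is flat is obtained from its bottom, up to homotopy, by attaching
cells of dimension at least two.
It costs no generator.
A piece whose bottom is primitive is obtained from its bottom by attaching one arc for
each of its handles.
For each $n$, these handles come from the lower blocks, the letters $x$, and the mirror
images of the letters $y$ and $y'$.
Their number is
\[3k+(2k+1)+(2k+2)+(4k+4)=11k+7.\]
The first terminal piece costs $\gamma$ generators.
Hence $\pi_1(M')$ is generated by $\gamma+Lj(11k+41)$ elements.
\end{proof}

\section{Sweep-outs and standard filtrations}\label{sec:sweep-out}

\subsection{Slices of a piece}\label{sub:slices}

Let $H$ be a piece with gate $\Sig$.
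Let $K\subset H$ be the union of the end defining $\Bc(H)$ with the cocores of the
$2$-handles, or a spine of $H$ if $H$ is terminal.
Then $H\setminus K\cong\Sig\times(0,1]$, where $\Sig\times\{1\}$ is the flat end
defining $\Ac(H)$.
Let $h:H\to[0,1]$ be the corresponding function, with $h^{-1}(0)=K$.
We call $\Sig(s):=h^{-1}(s)$, for $0<s<1$, a \emph{slice} of $H$.

We say that a closed surface $S\subset\Int(M)$ is \emph{generic} for $H$ if it contains
no arc of $K$, the critical points of $h|_S$ with values in $(0,1)$ are nondegenerate or
of birth-death type, and at most two of them lie in any one slice.

\begin{lemma}\label{lem:slice}
Let $S\subset\Int(M)$ be a closed connected orientable surface of genus at most $G$ that
is generic for $H$.
Then some slice of $H$ is transverse to $S$ and contains no essential curve of
intersection with $S$.
\end{lemma}

\begin{proof}
Assume that there is no such slice.
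For each regular value $s$ of $h|_S$, the curves of $S\cap\Sig(s)$ that are essential
in $\Sig(s)$ form a nonempty subset $X(s)\subset\Cc(\Sig)$.
Since $S$ misses $\partial M$, every curve of $X(s)$ is within distance $1$ of
$\Ac(H)$ when $s$ is near $1$.
When $s$ is near $0$, every curve of $X(s)$ is within distance $1$ of $\Bc(H)$.
For a flat end the reason is the same, and otherwise $S$ misses a small meridian of an
arc of $K$.

Choose regular values $s_0<\dots<s_n$, with $s_0$ and $s_n$ close to $0$ and $1$ in this
sense, and with at most one critical value in each $(s_i,s_{i+1})$.
The intersections of $S$ with $\Sig(s_i)$ and $\Sig(s_{i+1})$ differ by at most two
saddles in the same slice.
So a curve of $X(s_i)$ and a curve of $X(s_{i+1})$ meet at most four times, and their
distance is at most $9$.

Call $i$ \emph{compressing} if some curve of $S\cap\Sig(s_i)$ is nontrivial in
$\Sig(s_i)$ but null-homotopic in $M$.
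As $H$ is $\pi_1$-injective, such a curve belongs to $\Bc(H)$ by Dehn's lemma.
By \eqref{eq:distance}, $n$ is not compressing.
Let $p$ be the least index such that none of $p,\dots,n$ is compressing.
Then every curve of $X(s_p)$ is within distance $9$ of $\Bc(H)$.

For $p\le i\le n$, pick a curve $\ell_i\subset S\cap\Sig(s_i)$ that is essential in
$\Sig(s_i)$.
These curves are disjoint and nontrivial in $S$, so they fall into at most $3G$
parallelism classes in $S$.
Suppose that $\ell_i$ and $\ell_{i'}$, with $p<i,i'<n$, cobound an annulus
$A\subset S$.
A curve of $A\cap(\Sig(s_p)\cup\Sig(s_n))$ that is trivial in $A$ is trivial in its
slice.
Therefore $\ell_i$ is homotopic in $\Sig\times[s_p,s_n]$ either to $\ell_{i'}$, or to
the first core of $A$ that lies in $\Sig(s_p)\cup\Sig(s_n)$.
It follows that the curves $\ell_i$ represent at most $3G$ vertices of $\Cc(\Sig)$
outside $X(s_p)\cup X(s_n)$.
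Hence $d(H)\le9+9(3G+1)+1$, which contradicts \eqref{eq:distance}.
\end{proof}

Now let $f:M\to[0,1]$ be a sweep-out of a Heegaard splitting of genus at most $G$.
Thus the surfaces $f^{-1}(t)$ with $0<t<1$ are parallel Heegaard surfaces in $\Int(M)$,
and $f^{-1}(0)$ and $f^{-1}(1)$ are unions of graphs and boundary tori.
By Cerf's theory \cite{Ce70} (see also \cite{RS96,Jo10}), we may perturb $f$ so that
each of these surfaces is generic for every piece.

\begin{definition}
A slice is \emph{early} at $t$ if it contains a spine of itself on which $f<t$.
It is \emph{late} at $t$ if it contains a spine of itself on which $f>t$.
Here a spine of a surface is a connected graph that carries its fundamental group.
\end{definition}

A slice cannot be both early and late at $t$, since any two of its spines intersect.

\begin{lemma}\label{lem:spanning}
For each piece $H$, there is a nonempty open set of values $t$ at which $H$ has both an
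early slice and a late slice.
\end{lemma}

\begin{proof}
The values $t\in(0,1)$ at which $H$ has an early slice form an open set, and so do those
at which it has a late slice.
The first set contains all values near $1$, and the second contains all values near $0$.
By Lemma~\ref{lem:slice}, they cover $(0,1)$.
Hence they intersect.
\end{proof}

\subsection{Standard filtrations}\label{sub:standard}

Let $\Mh$ be a closed manifold obtained from $M$ by attaching a solid torus $B\times S^1$
to each boundary torus, where $B$ is a disk, so that the boundary circles of the gates
are fibers $\{\mathrm{pt}\}\times S^1$.
A Heegaard surface of $M$ is also one of $\Mh$.

For each face $F$, the product $F\times[0,1]$ between the two adjacent gates is called a
\emph{page}.
We speak of \emph{main pages} and \emph{block pages} according to the kind of the face.
We add to the solid tori the product regions between the letters and the gates of their
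pieces.
Then $\Mh$ cut along the gates consists of two handlebodies from the terminal pieces,
and of the following parts:
\begin{itemize}
\item the solid tori $B\times S^1$;
\item the pages, attached to the solid tori along $\partial F\times[0,1]$;
\item $1$-handles, one for each $2$-handle of a primitive end, lying next to the gate of
the piece.
\end{itemize}
The circle $\partial B$ is divided into arcs corresponding to the letters and arcs
running along the pages.

\begin{definition}
A filtration of $\Mh$ is \emph{standard} if the following hold.
\begin{enumerate}
\item Each gate is contained in a level, and distinct gates lie in distinct levels.
\item Away from the gates, the levels consist of \emph{sheets} $F\times\{\mathrm{pt}\}$
in the pages and of annuli $(\text{arc})\times S^1$ in the solid tori.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:standard}
If $g(M)\le G$, then $\Mh$ has a standard filtration of complexity at most $g(M)-1$.
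\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:spanning} to a splitting of genus $g(M)$.
We obtain distinct values $t_H$, one for each piece $H$, and slices $\Sig(s)$ and
$\Sig(s')$ of $H$ that are early and late at $t_H$.
We may take these slices to be transverse to all the surfaces $f^{-1}(t_H)$.
Those surfaces are the levels of a filtration of $\Mh$ of complexity $g(M)-1$.
We modify it by isotopies and by the operations of Section~\ref{sub:filtrations}.

Fix $H$, and let $S$ be the level coming from $t_H$.
Let $U\subset H$ be the product between the two slices.
The curves in which $S$ meets these slices are trivial or peripheral there.
Remove the trivial ones by surgery along disks in the slices, and then compress
$S\cap U$ in $U$ as far as possible.
The two slices still have spines on opposite sides of $S$, and their remaining
intersections with $S$ lie in collars of their boundaries.
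Regard these collars as part of the vertical boundary of $U$, and apply
Theorem~\ref{thm:product}.
Spheres and annuli parallel into the vertical boundary do not separate the two spines.
Hence $S\cap U$ has a component parallel to the gate.
These modifications take place inside $H$, so they can be made for all pieces
independently.
After an ambient isotopy of $\Mh$, condition (1) holds.

Let $N$ be the complement in $\Mh$ of thin open product neighborhoods of the gates.
The levels meet $N$ in a properly embedded surface $S'$ whose boundary consists of
fibers.
By the description above, $N$ is built from handlebodies by gluing along disks and
incompressible annuli.
So $N$ is irreducible, and the fibers are nontrivial in $\pi_1(N)$.
Compress $S'$ in $N$ as far as possible and delete the spheres.
Then isotope $S'$ off the $1$-handles, and so that it meets the annuli
$\partial F\times[0,1]$ in fibers only.
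Its intersections with the pages and the solid tori are then incompressible, and it
misses the two terminal handlebodies.
By Theorem~\ref{thm:product}, its components in the pages are sheets and
boundary-parallel annuli, and we push the latter into the solid tori.
Finally, an incompressible surface in $B\times S^1$ bounded by fibers is isotopic to a
union of annuli $(\text{arc})\times S^1$.
This gives (2).
\end{proof}

\begin{proposition}\label{prop:hyperbolic}
The interior of $M$ has a complete hyperbolic structure of finite volume.
\end{proposition}

\begin{proof}
Let $S\subset\Int(M)$ be an incompressible torus in general position.
By Lemma~\ref{lem:slice}, each piece has a slice that meets $S$ only in trivial and
peripheral curves.
The trivial ones can be removed by isotopy, because $M$ is irreducible.
So we may assume that $S$ meets the gates only inside a collar of $\partial M$.
We now repeat the isotopies in the last paragraph of the previous proof, with this
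collar in place of the solid tori.
All faces have negative Euler characteristic, so $S$ contains no sheet.
Thus $S$ is isotopic into the collar, and it is parallel to $\partial M$.

The gate between two consecutive periods is a closed incompressible surface of genus
$\gamma\ge2$.
Since $\partial M\ne\emptyset$, the manifold $M$ is not Seifert fibered.
The conclusion follows from Thurston's hyperbolization theorem \cite{Th82}.
\end{proof}

\section{Proof of Theorem~\ref{thm:cusped}}\label{sec:proof}

Throughout this section, we fix a standard filtration of $\Mh$.
By a \emph{period} we now mean the submanifold $\Pc\subset\Mh$ between the gates
$\Sig_0$ and $\Sig_{8j}$ of one period of the construction.
These closed gates are components of levels.
So the part of a slab lying in $\Pc$ is a union of components of that slab, and we call
it a \emph{slab of $\Pc$}.

\subsection{The complexity of a slab}\label{sub:slab}

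The sheets cut the pages into \emph{segments}.
A segment in a slab $R$ is a \emph{sink} if both of its horizontal sides lie in
$\partial_-R$, and a \emph{source} if both lie in $\partial_+R$.
The levels cut each base disk $B$, along \emph{level arcs}, into disks that we call
\emph{regions}.

Let $D$ be a region with $D\times S^1\subset R$.
Its boundary is a union of level arcs, arcs of letters, and arcs along segments.
The annulus over the arc of a letter lies in a gate, apart from the disks where
$1$-handles are attached.
So it makes sense to ask whether a level arc or the arc of a letter lies in
$\partial_-R$.

\begin{definition}
A \emph{foot} of $D$ is a level arc or the arc of a flat letter that lies in
$\partial_-R$.
A \emph{ridge} of $D$ is an arc along a sink, or the arc of a primitive letter that lies
in $\partial_-R$.
We denote the numbers of feet and ridges by $\phi(D)$ and $\rho(D)$, and we put
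\[\nu(D):=\max\{\phi(D)-1-\rho(D),\,0\}.\]
\end{definition}

\begin{lemma}\label{lem:slab}
Let $R$ be a slab of a period.
Let $\eta(R)$ be the number of $1$-handles in $R$ whose adjacent gate lies in
$\partial_-R$.
Then
\[\delta^+(R)\ge\eta(R)+\sum_{X}|\chi(X)|+\sum_D\nu(D),\]
where $X$ runs over the sinks and $D$ over the regions in $R$.
In particular, $\delta^+(R)\ge0$.
\end{lemma}

\begin{proof}
Remove all $1$-handles from $R$, and call the result $R'$.
A handle counted by $\eta(R)$ adds a $1$-cell to $(R',\partial_+R')$.
The other handles lie along $\partial_+R$ and do not affect $H_0$ or $H_1$ of this pair.
Hence $\delta^+(R)=\eta(R)+\delta(R',\partial_+R')$.

Let $A$ be the union of $\partial_+R'$ and the segments in $R'$ that are not sinks.
Every component of $A$ meets $\partial_+R'$, so
$\delta(R',\partial_+R')\ge\delta(R',A)$.
For a region $D$, let $O_D\subset\partial D$ be the union of the arcs that are neither
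feet nor ridges.
By excision, $(R',A)$ has the homology of the union of the pairs
$(D\times S^1,O_D\times S^1)$ and the sinks, glued along annuli disjoint from the sets
$O_D\times S^1$.
We have $\delta=0$ for an annulus, $\delta=|\chi(X)|$ for a sink $X$, and
$\delta(D\times S^1,O_D\times S^1)=b_1(D,O_D)$.
So \eqref{eq:MV} gives
\[\delta(R',A)\ge\sum_X|\chi(X)|+\sum_Db_1(D,O_D).\]
No two feet of $D$ are adjacent, and both neighbors of a ridge are feet.
Thus the arc between two consecutive feet is either a ridge or a component of $O_D$.
It follows that $O_D$ has at least $\phi(D)-\rho(D)$ components, and so
$b_1(D,O_D)\ge\nu(D)$.
\end{proof}

Reversing the order of the slabs gives a corresponding estimate for $\delta^-(R)$, with
sources in place of sinks.

\subsection{The complexity of a period}\label{sub:period}

The heart of the proof is the next estimate.

\begin{proposition}\label{prop:period}
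For every period $\Pc$, we have
\[\frac12\sum_R\bigl(\delta^-(R)+\delta^+(R)\bigr)\ge\frac{67}{3}jk-58k-2j^2,\]
where $R$ runs over the slabs of $\Pc$.
\end{proposition}

\begin{proof}
Every main face satisfies $|\chi(F_m)|\ge45jk$.
If a main page of $\Pc$ contains a sink or a source, the inequality therefore follows
from Lemma~\ref{lem:slab}.
So we assume that there is none.
Then the slabs are met in monotone order as we go up through the main pages and main
gates.
Reversing the filtration if necessary, we may assume that they are met from earlier to
later.

Let $S_m$ be the part in $\Pc$ of the level containing $\Sig_m$.
The \emph{first half} consists of the slabs of $\Pc$ earlier than $S_{4j}$, and the
\emph{second half} of the others.
For $1\le n\le j$, let $J_n$ be the set of slabs of $\Pc$ between $S_{4n-4}$ and
$S_{4n}$.
Put
\[\Delta:=\sum_{\text{first half}}\delta^+(R),\qquad
\ol\Delta:=\sum_{\text{second half}}\delta^-(R).\]
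Let $\sigma$ and $\ol\sigma$ be the numbers of sheets of $S_{4j}$ in the pages of the
lower and the upper blocks.
There is no sheet of $S_{4j}$ in a main page, so
$\chi(S_{4j})=\chi(\Sig_{4j})-3(\sigma+\ol\sigma)$.
Since $\chi(\Sig_0)=\chi(\Sig_{8j})$, formula \eqref{eq:duality} shows that the left-hand
side in the proposition equals $\sum_R\delta^-(R)$.
Applying \eqref{eq:duality} to the first half and using \eqref{eq:euler}, we get
\begin{equation}\label{eq:halves}
\sum_R\delta^-(R)=\Delta+\ol\Delta-j(k+5)+\tfrac32(\sigma+\ol\sigma).
\end{equation}

We estimate $\Delta$.
A lower block is \emph{upright} if its $1$-handles lie on the earlier side of its gate,
and \emph{inverted} otherwise.
Let $\alpha$ be the number of inverted lower blocks whose gates are earlier than
$S_{4j}$.
Let $\beta$ be the number of sinks in the first half.
All of these sinks lie in block pages, and have Euler characteristic $-3$.
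The $1$-handles belonging to the letters $y$ and $y'$ are counted by $\eta$, and so are
the three $1$-handles of an inverted block.
Let $B$ and $B'$ be the base disks for $T$ and $T'$, and let $\nu(B)$ and $\nu(B')$ be
the sums of $\nu(D)$ over their regions in the first half.
Lemma~\ref{lem:slab} gives
\begin{equation}\label{eq:first}
\Delta\ge(6k+6)j+3\alpha+3\beta+\nu(B')+\nu(B).
\end{equation}
In what follows, we view words and rows as arcs in $\partial B$ or $\partial B'$.
Note that the arcs $P_n$ and $Q'_n$ lie in slabs of $J_n$, because they involve no block.

\begin{claim}\label{clm:Bprime}
We have $\nu(B')\ge(j-7)(4k+2)-\alpha-\beta$.
\end{claim}

\begin{proof}
Remove from $B'$ the level arcs of $S_{4n-4}$ and $S_{4n}$, and let $E'_n$ be the
component containing $Q'_n$.
The connected sets $E'_1,\dots,E'_j$ are disjoint.
The cyclic order on $\partial B'$ has two consequences.
\begin{itemize}
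\item For each $e$, there is at most one $n$ such that $E'_n$ meets $P^e_n$.
\item If $n<n'$, and $E'_n$ and $E'_{n'}$ meet the $e$-th and the $e'$-th row, then
$e\ge e'$.
Hence at most three of the sets $E'_n$ meet more than one row.
\end{itemize}
So for at least $j-7$ values of $n$, the set $E'_n$ meets at most one row and meets none
of $P^1_n,\dots,P^4_n$.
Fix such an $n$.

The only letters $y'$ in slabs of $J_n$ are those in $P^1_n,\dots,P^4_n$.
Thus every ridge in $E'_n$ comes from a sink or from an inverted lower block.
Such a sink or block has one ridge in each row, all in the same slab.
So it gives at most one ridge in $E'_n$, and it does so for at most one $n$.

The regions in $E'_n$ are glued along level arcs in the pattern of a tree, and each of
these arcs is a foot of one of the two adjacent regions.
The $4k+3$ letters $u$ of $Q'_n$ are also feet.
Therefore the sum of $\phi(D)-1$ over these regions is at least $4k+2$.
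Summing over $n$ and subtracting the ridges proves the claim.
\end{proof}

We turn to the disk $B$.
A \emph{mark} is the arc of a letter $u$ in one of $Q_1,\dots,Q_j$, or the arc of the
letter $c_i$ of an upright lower block.
Each mark is a foot of the region containing it.
The marks are linearly ordered along $Q_1,\dots,Q_j$, and the arc of $\partial B$ between
two consecutive marks is called a \emph{gap}.

Consider a page of a lower block below $H_{4n-1}$.
We say that it is \emph{good} if the block is upright and the whole page is earlier than
$S_{4n}$.
A good page determines a gap between the letter $c_i$ of the block and a neighboring
letter $u$.
We call this a \emph{good gap}.
It is entirely earlier than $S_{4n}$.

Suppose that a page of a lower block is not good and has no sheet of $S_{4j}$.
Then it lies in the first half.
Either its block is counted by $\alpha$, or the block is upright and the latest segment of
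the page is a sink.
Hence
\begin{equation}\label{eq:gaps}
\#\{\text{good gaps}\}\ge2jk-2\alpha-\beta-\sigma.
\end{equation}

We now add the regions of $B$ in the first half one at a time, in the order of their
slabs.
At each moment, let $Z$ be the union of the closed regions added so far.
We divide the marks into \emph{classes}, using the equivalence relation generated by the
following rules: two marks are equivalent if they lie in the same component of $Z$, or if
they are the ends of a gap that is not good.
Let $\mu(D)$ be the amount by which the number of classes drops when $D$ is added.
The region $D$ meets $Z$ and the marks only in its feet, so
\begin{equation}\label{eq:mu}
\nu(D)\ge\mu(D)-\rho(D).
\end{equation}
At the end there is only one class.
Thus $\sum_D\mu(D)$ is the number of good gaps.

Remove from $B$ the level arcs of $S_{4n-4}$ and $S_{4n}$, and let $E_n$ be the component
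containing $P_n$.
Let $\mu_n$ be the sum of $\mu(D)$ over the regions in $E_n$, and put
\[\Gamma:=\sum_{n=1}^j\min\{2k+2,\ \mu_n\}.\]
The ridges of $B$ in the first half are the letters $y$ and one arc for each sink.
The $2k+2$ letters $y$ of $P_n$ lie in $E_n$.
In those $E_n$ with $\mu_n\le2k+2$ we use $\nu(D)\ge0$, and everywhere else we use
\eqref{eq:mu}.
Together with \eqref{eq:gaps}, this yields
\begin{equation}\label{eq:B}
\nu(B)\ge2jk-2\alpha-2\beta-\sigma-\Gamma.
\end{equation}

Let $\theta$ be the largest $n$ such that $E_n$ meets some $Q_p$ with $p\ge n$.
If there is no such $n$, put $\theta:=0$.

\begin{claim}\label{clm:Gamma}
We have $\Gamma\le\frac23(k+1)j+2k+2+j^2$.
If $\theta=0$, then $\Gamma\le j^2$.
\end{claim}

\begin{proof}
Fix $n$.
Let $\Lambda$ be a set of marks containing every mark that is earlier than $S_{4n}$ and
lies in a word $Q_p$ met by $E_n$.
Let $\lambda$ be the number of classes that meet $\Lambda$.
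This number never increases.
We first show that
\begin{equation}\label{eq:drop}
\mu_n\le j+(\text{the drop of $\lambda$ while the regions in $J_n$ are added}).
\end{equation}
Each word $Q_p$ not met by $E_n$ is cut off from $E_n$ by one level arc in the frontier of
$E_n$.
Call this arc \emph{special} if it belongs to $S_{4n-4}$.
Let $\lambda'$ be the number of components of $Z$ that contain a special arc but no mark of
$\Lambda$.
When $J_n$ begins, the special arcs already lie in $Z$.
So $\lambda'\le j$ at that moment, and $\lambda'$ does not increase afterwards.

Suppose that a region $D$ in $E_n$ is about to be added.
Consider the marks in $D$, and the components of $Z$ that meet $D$ and contain a mark.
Assume that those containing a mark of $\Lambda$ represent $a$ classes, and that there are
$b$ others.
Each of the others contains a mark in a word not met by $E_n$.
Since no region later than $S_{4n}$ has been added, it contains a special arc.
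If $a+b=0$, then $\mu(D)=0$.
Otherwise $\mu(D)\le a+b-1$.
If $a\ge1$, then $\lambda$ drops by at least $a-1$ and $\lambda'$ by at least $b$.
If $a=0$, then $\lambda'$ drops by at least $b-1$.
So $\lambda+\lambda'$ drops by at least $\mu(D)$ in every case, and \eqref{eq:drop} follows.

Let $n>\theta$.
Then we can take $\Lambda$ to be the set of marks in $Q_1,\dots,Q_{n-1}$.
These lie in a single class when $J_n$ begins, because the good gaps between them are
already contained in $Z$.
Hence $\mu_n\le j$.
This settles the case $\theta=0$.

Now suppose that $\theta\ge1$, and let $n<\theta$.
The set $E_\theta$ joins $P_\theta$ to some $Q_p$ with $p\ge\theta$, and so it separates
$P_n$ from $Q_1,\dots,Q_{\theta-1}$ in $B$.
Thus $E_n$ meets none of these words.
The letters $u$ of $Q_\theta,\dots,Q_j$ are later than $S_{4n}$.
So for all $n<\theta$ we can use the same set $\Lambda$, namely the set of marks $c_i$ in
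$Q_\theta,\dots,Q_j$.
By \eqref{eq:drop},
\[\sum_{n<\theta}\mu_n\le k(j-\theta+1)+j(\theta-1).\]
A minimum is at most any weighted average, so
\begin{align*}
\sum_{n<\theta}\min\{2k+2,\mu_n\}
&\le\tfrac13(2k+2)(\theta-1)+\tfrac23\sum_{n<\theta}\mu_n\\
&\le\tfrac23(k+1)j+j(\theta-1).
\end{align*}
The term with $n=\theta$ is at most $2k+2$, and each later term is at most $j$.
\end{proof}

We combine \eqref{eq:first}, Claim~\ref{clm:Bprime} and \eqref{eq:B}.
The terms in $\alpha$ and $\beta$ cancel, and we obtain
\[\Delta\ge12jk+8j-28k-14-\sigma-\Gamma.\]
Taking mirror images and reversing the order of the slabs, we define $\ol E_n$,
$\ol\Gamma$ and $\ol\theta$ for the second half.
The only property of the order on $\partial B$ used so far is that
$P_1,\dots,P_j,Q_1,\dots,Q_j$ occur in this cyclic order, and the barred words have the
same property.
So Claim~\ref{clm:Gamma} holds for $\ol\Gamma$ and $\ol\theta$, and
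\[\ol\Delta\ge12jk+8j-28k-14-\ol\sigma-\ol\Gamma.\]

At least one of $\theta$ and $\ol\theta$ is zero.
Otherwise $E_\theta$ would join a word $P_n$ to a word $Q_p$, and $\ol E_{\ol\theta}$ would
join a word $\ol P_{n'}$ to a word $\ol Q_{p'}$.
These two pairs are linked in $\partial B$, whereas the two sets are disjoint because they
lie in different halves.
Hence Claim~\ref{clm:Gamma} gives
\[\Gamma+\ol\Gamma\le\tfrac23(k+1)j+2k+2+2j^2.\]
Substituting in \eqref{eq:halves}, we conclude that
\begin{align*}
\sum_R\delta^-(R)&\ge23jk+11j-56k-28-\Gamma-\ol\Gamma\\
&\ge\tfrac{67}{3}jk-58k-2j^2+\bigl(\tfrac{31}{3}j-30\bigr).
\end{align*}
The last term is positive, as $j\ge7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusped}]
In view of Propositions~\ref{prop:rank} and \ref{prop:hyperbolic}, only the lower bound for
$g(M)$ remains.
It is clear if $g(M)>G=23jkL$.
Otherwise, Proposition~\ref{prop:standard} provides a standard filtration of complexity at
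most $g(M)-1$.
The complexity equals $\frac12\sum_R(\delta^-(R)+\delta^+(R))$, and this sum splits into the
contributions of the $L$ periods and of the two terminal handlebodies.
The latter are nonnegative, so the bound follows from Proposition~\ref{prop:period}.
\end{proof}

\section{Closed examples}\label{sec:closed}

We use the following consequence of the work of Moriah--Rubinstein \cite{MR97} and
Futer--Purcell \cite{FP13}.

\begin{theorem}[{\cite[Theorem~1.1]{FP13}}]\label{thm:filling}
Let $M$ be a compact orientable $3$-manifold whose interior is hyperbolic of finite volume,
with a fixed choice of disjoint cusp neighborhoods.
For every $g$, there is a constant $\ell$ with the following property.
Suppose that a slope is chosen on each boundary torus, so that this slope and all slopes
meeting it once have length greater than $\ell$.
Then every Heegaard surface of genus at most $g$ in the filled manifold is isotopic to a
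Heegaard surface of $M$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $c>0$.
Put $k=j^2$.
As $j\to\infty$, we have
\[\frac{\frac{67}{3}jk-58k-2j^2}{j(11k+50)}\longrightarrow\frac{67}{33}.\]
Fix $j\ge7$ so that this quotient exceeds $c$.
The number $\gamma$ in Theorem~\ref{thm:cusped} does not depend on $L$.
So for large $L$ that theorem gives a manifold $M$ with $g(M)>c\cdot r(M)$.

Apply Theorem~\ref{thm:filling} with $g=g(M)$.
Each boundary torus has only finitely many slopes of length at most $\ell$.
Since the Farey graph has infinite diameter, there are arbitrarily long slopes satisfying
the hypothesis.
By Thurston's Dehn filling theorem \cite{Th82}, we can choose them so that the filled
manifold $M^*$ is closed and hyperbolic.
Then $g(M^*)\ge g(M)$, and $r(M^*)\le r(M)$ because $\pi_1(M^*)$ is a quotient of
$\pi_1(M)$.
Therefore $g(M^*)>c\cdot r(M^*)$.
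\end{proof}

\end{document}
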